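\documentclass[12pt,letterpaper,reqno]{amsart}

\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\gEM}{\gamma_{{\rm EM}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rek}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Extremal Euler-Kronecker Constants and Class Numbers]{Extremal Euler-Kronecker Constants and Class Numbers of Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Riemann hypothesis controls the primes of a global field only beyond the square of the logarithm of its discriminant, and this costs a factor of 2 in the classical bounds at $s=1$. For example, Ihara proved that the Euler-Kronecker constant of a curve of genus $g$ over a fixed finite field $\F_q$ is at most $2\log g+O(1)$. We show that for function fields the factor of 2 cannot be removed. We first construct curves of genus $O(n^2q^{\lceil n/2\rceil})$ with no point of degree at most $n$, which halves the exponent in a theorem of Stirpe and matches the exponent in Weil's lower bound. We then prove that the largest Euler-Kronecker constant in genus $g$ is asymptotic to $2\log g$, and that the smallest number of rational points on a Jacobian of dimension $g$ is asymptotic to $e^{-\gEM}(q-1)q^{g-1}/(2\log_q g)$, where $\gEM$ is the Euler-Mascheroni constant.
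\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

In 1928 Littlewood \cite{Li} showed, assuming the Generalized Riemann Hypothesis, that a quadratic character $\chi$ of conductor $D$ satisfies
\[
\frac{(1+o(1))\,\zeta(2)}{2e^{\gEM}\log\log D}\ \le\ L(1,\chi)\ \le\ (2+o(1))\,e^{\gEM}\log\log D,
\]
where $\gEM$ is the Euler-Mascheroni constant. The number 2 appears because the hypothesis lets one cut off the Euler product near $(\log D)^2$, and no earlier. The known extreme examples have unusual behavior only at primes up to about $\log D$, and in this family the factor of 2 is expected to be spurious (see \cite{GS}). The same factor occurs in bounds for the zeta function of an arbitrary global field, and one may ask whether it is spurious there too. This paper answers the question for function fields, where the Riemann hypothesis is a theorem of Weil.

By a \emph{curve} we mean a smooth, projective, geometrically irreducible curve over $\F_q$. The question takes three forms.

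The first concerns points of small degree. If a curve of genus $g$ has no closed point of degree at most $n$, then Weil's bound gives $g\ge \frac12q^{n/2}$. In the other direction, Stirpe \cite{St} used ray class fields to produce curves of genus at most $C_p\,q^n$ with no point of degree less than $n$, where $p$ is the characteristic. This is the best general construction known to us, and it is the square of the lower bound.

The second concerns the \emph{Euler-Kronecker constant}
\begin{equation}
\gamma_X\ =\ \lim_{s\to1}\left(\frac{\zeta_X'}{\zeta_X}(s)+\frac1{s-1}\right)
\end{equation}
of a curve $X$. Ihara \cite{Ih}, who began the systematic study of this invariant, proved that $\gamma_X\le 2\log g+O_q(1)$, along with a conditional analogue for number fields.

The third concerns the class number $h_X$, that is, the number of rational points on the Jacobian. Lachaud and Martin-Deschamps \cite{LMD} proved that
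\[
h_X\ \ge\ \frac{q^{g-1}(q-1)^2}{(q+1)(g+1)},
\]
and many refinements have followed; see \cite{AHL,BR}. For fixed $q$ and large $g$, Littlewood's method gives a lower bound of order $q^g/\log g$, and hyperelliptic curves come within a constant factor of it \cite{Lu}.

To our knowledge, neither the correct exponent in the first problem nor the correct constant in the other two has been determined. We show that in all three cases the bound supplied by the Riemann hypothesis gives the correct answer.

\subsection{Explicit formulas}

From now on, implied constants may depend on $q$ but on nothing else. For a curve $X$ of genus $g\ge2$ write $N_d=N_d(X)=\#X(\F_{q^d})$. We have $\zeta_X(s)=Z(q^{-s})$, where
\begin{equation}
Z(u)\ =\ \exp\left(\sum_{d=1}^\infty \frac{N_du^d}{d}\right)\ =\ \frac{L(u)}{(1-u)(1-qu)}
\end{equation}
and $L$ is a polynomial with $h_X=L(1)=q^gL(1/q)$. Weil's bound reads
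\begin{equation}\label{eq:weil}
|N_d-q^d-1|\ \le\ 2gq^{d/2}.
\end{equation}
Now $-\zeta_X'/\zeta_X(s)=\log q\sum_d N_dq^{-ds}$ for $\Re s>1$, while
\[
\log q\sum_{d=1}^\infty q^{d(1-s)}\ =\ \frac1{s-1}-\frac{\log q}2+O(|s-1|)
\]
as $s\to1^+$. Also $L(u)=(1-u)\exp\left(\sum_d(N_d-q^d)u^d/d\right)$ for $|u|<q^{-1/2}$. Therefore
\begin{align}
\gamma_X &\ =\ \log q\left(\frac12+\sum_{d=1}^\infty\left(1-\frac{N_d}{q^d}\right)\right), \label{eq:gamma}\\
h_X &\ =\ (q-1)q^{g-1}\exp\left(-\sum_{d=1}^\infty\frac1d\left(1-\frac{N_d}{q^d}\right)\right). \label{eq:h}
\end{align}
Set $\nu=\lceil 2\log_q g\rceil$. By \eqref{eq:weil} we have $\sum_{d>\nu}|1-N_d/q^d|=O(1)$, and $\sum_{d\le\nu}1/d=\log\nu+\gEM+O(1/\nu)$. If we define
\begin{equation}
S_1(X)\ :=\ \sum_{d\le\nu}\frac{N_d}{q^d}, \qquad S_2(X)\ :=\ \sum_{d\le\nu}\frac{N_d}{d\,q^d},
\end{equation}
then \eqref{eq:gamma} and \eqref{eq:h} give the following standard expansions.

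\begin{thm}[Expansions for $\gamma_X$ and $h_X$]\label{thm:expansion}
Every curve $X$ of genus $g\ge2$ over $\F_q$ satisfies
\begin{align}
\gamma_X &\ =\ 2\log g-S_1(X)\log q+O(1),\\
h_X &\ =\ \frac{(q-1)q^{g-1}}{2e^{\gEM}\log_qg}\,\exp\left(S_2(X)+O\left(\frac1{\log g}\right)\right).
\end{align}
\end{thm}

Ihara's upper bound and the Littlewood-type lower bound come from discarding the non-negative sums $S_1$ and $S_2$. For these bounds to be sharp, there must be curves with far fewer than $q^d$ points over $\F_{q^d}$ for nearly all $d\le\nu$.

\subsection{Main results}

We begin with points of small degree.

\begin{thm}\label{thm:pointless}
For every prime power $q$ and every integer $n\ge1$, there is a curve over $\F_q$ of genus
\begin{equation}
g\ \le\ 43\,n^2q^{\lceil n/2\rceil}
\end{equation}
that has no closed point of degree at most $n$. It may be taken to be a tamely ramified abelian cover of $\PP^1$.
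\end{thm}

Thus for fixed $q$ the least genus of such a curve is $q^{n/2+O(\log n)}$ as $n\to\infty$. For fixed even $n$ and varying $q$, it lies between two constant multiples of $q^{n/2}$.

Theorem \ref{thm:pointless} does not by itself bound $S_1$ and $S_2$. The factor $n^2$ leaves a short range of degrees $n<d\le\nu$ in which Weil's bound is too weak. By treating this range with a sieve, we obtain asymptotic formulas that hold for all large genera.

\begin{thm}[Extremal Values]\label{thm:main}
Fix a prime power $q$, and let $X$ run over all curves of genus $g$ over $\F_q$. As $g\to\infty$,
\begin{align}
\max_X\gamma_X &\ =\ 2\log g+O(\log\log g), \label{eq:maingamma}\\
\min_Xh_X &\ =\ \frac{(q-1)q^{g-1}}{2e^{\gEM}\log_qg}\left(1+O\left(\frac{\log\log g}{\log g}\right)\right). \label{eq:mainh}
\end{align}
For each large $g$ a single curve satisfies both estimates, and the least degree of a closed point on it is $2\log_qg+O(\log\log g)$.
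\end{thm}

\begin{rek}
We do not settle the corresponding questions for number fields. Our construction uses a twist by a constant field extension, for which we know no substitute in characteristic zero. We also do not determine the second-order terms in Theorem \ref{thm:main}, or the dependence on $q$ in Theorem \ref{thm:pointless} when $n$ is odd and fixed (for $n=1$ see \cite{HLT}).
\end{rek}

The construction has two ingredients. The first is classical: an element of an imaginary quadratic order of discriminant $D$ that is not rational has norm at least $|D|/4$. See \cite[Lemma 2.4]{MP} for a version over CM-fields. Fiori \cite{Fi} used this gap to show that the least totally split prime of a number field can be nearly as large as the Riemann hypothesis allows. The gap alone is not enough here, because a ring class field has very many primes of small norm lying over the inert primes. The second ingredient removes all of these at once. We adjoin a further ring class character of small order and twist it by the degree map. The character vanishes on every divisor fixed by conjugation, so the splitting of such a divisor depends only on its degree.

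Section \ref{sec:construction} contains the polynomial form of the gap, the construction of the curves and the proof of Theorem \ref{thm:pointless}. In Section \ref{sec:extremal} we reduce $S_1$ to a count of irreducible polynomials by averaging over the twist, bound this count with Selberg's sieve, and deduce Theorem \ref{thm:main}. Appendix \ref{sec:appendix} recalls how to pass to an arbitrary large genus.

\section{Proof of Theorem \ref{thm:pointless}}\label{sec:construction}

We work in the quadratic extension $\F_q(x)/\F_q(t)$, where $t=x^2-x$. Its non-trivial automorphism is $x\mapsto1-x$ in every characteristic. The \emph{conjugate} of a monic polynomial $P\in\F_q[x]$ of degree $d$ is the monic polynomial
\begin{equation}
P^*(x)\ :=\ (-1)^dP(1-x).
\end{equation}

\subsection{Lemmas on conjugate polynomials}

Put $\epsilon_d=1$ if $d$ is even and $\epsilon_d=2x-1$ if $d$ is odd. Writing a polynomial $Q$ as $A(t)+xB(t)$, one checks that
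\begin{equation}\label{eq:parity}
Q(1-x)=(-1)^dQ(x)\quad\Longleftrightarrow\quad Q\in\epsilon_d\,\F_q[t].
\end{equation}

\begin{lem}\label{lem:count}
The number of monic irreducible $\pi\in\F_q[x]$ of degree $j$ with $\pi\ne\pi^*$ is $q^j/j+O(q^{j/2}/j)$. It is positive unless $(q,j)=(2,2)$.
\end{lem}

\begin{proof}
For $j=1$ the estimate is trivial, and $x^*=x-1\ne x$. Let $j\ge2$, and let $\xi$ be a root of an irreducible $\pi=\pi^*$ of degree $j$. Then $1-\xi=\xi^{q^i}$ for some $0\le i<j$. Here $i\neq0$ because $2\xi\ne1$, and $\xi^{q^{2i}}=\xi$, so $i=j/2$. Hence there are no such $\xi$ if $j$ is odd, and at most $q^{j/2}$ if $j$ is even. Fewer than $2q^{j/2}$ elements of $\F_{q^j}$ lie in a proper subfield. Therefore more than $q^j-3q^{j/2}$ elements are roots of the polynomials being counted. This proves the estimate, and it gives positivity when $q^{j/2}\ge3$. For odd $j\ge3$ every monic irreducible is counted. The only remaining case is $(q,j)=(2,2)$.
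\end{proof}

The next lemma is the gap on which the construction rests. It is also a signed variant of the argument of Bose and Chowla \cite{BC}.

\begin{lem}\label{lem:gap}
Let $f\ne f^*$ be monic and irreducible of degree $m$, and let $\alpha$ be a root of $f$. Let $P$ be monic of degree $d$, with $P\ne P^*$ and $P(\alpha)=P^*(\alpha)$. Then $ff^*$ divides $P-P^*$, and $d>2m$.
\end{lem}

\begin{proof}
The polynomial $R=P-P^*$ is non-zero, has degree less than $d$, and satisfies
\begin{equation}\label{eq:Rparity}
R(1-x)\ =\ (-1)^{d+1}R(x).
\end{equation}
It vanishes at $\alpha$, and so also at $1-\alpha$, which is a root of $f^*$. Thus $ff^*\mid R$ and $2m\le\deg R<d$.
\end{proof}

\subsection{Construction of the curves}\label{sec:curves}

We use the following case of the existence theorem of class field theory (see Chapter VI of \cite{Se}).

\begin{thm}\label{thm:cft}
Let $M\in\F_q[x]$ be non-zero and let $G$ be a finite abelian group. Let $\Psi$ be a homomorphism to $G$ from the group of divisors on $\PP^1_{\F_q}$ supported away from the zeros of $M$. Assume that $\Psi(\dv\phi)$ is trivial whenever $\phi\equiv1\bmod M$, and that $\Psi$ maps the divisors of degree zero onto $G$. Then there is a unique geometrically irreducible Galois cover $X\to\PP^1$ with group $G$, unramified away from the zeros of $M$, in which the Frobenius element of each place $v\nmid M$ is $\Psi(v)$.
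\end{thm}

Fix $m\ge1$ with $(q,m)\ne(2,2)$, and make the following choices.
\begin{itemize}
\item Let $r$ be a prime, different from the characteristic, with $3m+2\le r\le6m+1$. This interval contains at least two primes, by inspection for $m=1$ and by Ramanujan's form of Bertrand's postulate \cite{Ra} for $m\ge2$. (The latter says that $(y/2,y]$ contains at least two primes once $y\ge11$.) Put $e=r-1$, so that $e>3m$ and $r\mid q^e-1$.
\item Let $f\ne f^*$ and $f_1\ne f_1^*$ be monic irreducibles of degrees $m$ and $e$, with roots $\alpha\in\F_{q^m}$ and $\beta\in\F_{q^e}$. They exist by Lemma \ref{lem:count}. Put $M=ff^*f_1f_1^*$, a product of four distinct irreducibles.
\item Let $\chi:\F_{q^e}^\times\to\Z/r\Z$ be a surjective homomorphism. As $r$ is odd, $\chi(-1)=0$.
\end{itemize}

Let $G=\F_{q^m}^\times\times\Z/r\Z$, whose identity is $(1,0)$. A divisor $D$ of degree $d$ that is prime to $M$ can be written as $\dv\phi+d\cdot\infty$, where $\phi\in\F_q(x)^\times$ is unique up to a constant factor. For $c\in\Z/r\Z$ define
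\begin{equation}\label{eq:Psi}
\Psi_c(D)\ :=\ \left((-1)^d\frac{\phi(\alpha)}{\phi(1-\alpha)},\ \ \chi\left(\frac{\phi(\beta)}{\phi(1-\beta)}\right)+cd\right).
\end{equation}
This homomorphism is trivial on $\dv\phi$ if $\phi\equiv1\bmod M$. By the Chinese remainder theorem the four values of $\phi$ in \eqref{eq:Psi} can be prescribed independently, so the divisors of degree zero map onto $G$. Let $X_c\to\PP^1$ be the cover given by Theorem \ref{thm:cft}.

We identify a monic polynomial $P$ with its divisor of zeros. If $P$ is prime to $M$ and has degree $d$, then
\begin{equation}\label{eq:PsiP}
\Psi_c(P)\ =\ \left(\frac{P(\alpha)}{P^*(\alpha)},\ \ \chi\left(\frac{P(\beta)}{P^*(\beta)}\right)+cd\right).
\end{equation}

\begin{lem}\label{lem:genus}
The cover $X_c\to\PP^1$ is tamely ramified, and the genus of $X_c$ is at most $r(m+r-2)q^m\le43m^2q^m$.
\end{lem}

\begin{proof}
The order $|G|=r(q^m-1)$ is prime to the characteristic, so the cover is tame. It has at most $2m+2e$ geometric branch points. By the Riemann-Hurwitz formula its genus is at most
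\[
1+r(q^m-1)(m+e-1)\ \le\ r(m+r-2)q^m,
\]
and $r(m+r-2)\le(6m+1)(7m-1)\le43m^2$.
\end{proof}

\subsection{Evaluation of $N_d$}

Let $b=\chi(f(\beta)/f^*(\beta))$. Call $c\in\Z/r\Z$ \emph{admissible} if $c\ne0$ and $cm\ne\pm b$. Since $r\nmid m$, there are at least $r-3\ge2$ admissible values.

For $\xi\in\F_{q^d}$ let
\[
P_\xi(x)\ =\ \prod_{i=0}^{d-1}\left(x-\xi^{q^i}\right)
\]
be its characteristic polynomial over $\F_q$, and set
\begin{equation}
T_d\ :=\ \#\left\{\xi\in\F_{q^d}\ :\ P_\xi\ne P_\xi^*,\ \ P_\xi(\alpha)=P_\xi^*(\alpha)\right\}.
\end{equation}

\begin{prop}\label{prop:points}
For $1\le d\le3m$ we have
\begin{equation}
\sum_{c\ {\rm admissible}}N_d(X_c)\ \le\ rq^m\,T_d.
\end{equation}
\end{prop}

\begin{proof}
Let $c$ be admissible. Note that $d<e<r$, so $cd\ne0$ in $\Z/r\Z$. We sort the points of $X_c(\F_{q^d})$ by their image $\xi\in\PP^1(\F_{q^d})$. If $\xi$ lies on an unramified place $v$, then the $q^d$-power Frobenius acts on the fiber through $\Psi_c\big((d/\deg v)\,v\big)$. The fiber has $|G|$ points over $\F_{q^d}$ if this element is trivial, and none otherwise.

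There are no points over $\infty$, because the second component of $\Psi_c(d\cdot\infty)$ is $cd\ne0$. There are none over the roots of $f_1f_1^*$, because these have degree $e>d$.

Suppose that $\xi$ is a root of $ff^*$, so that $m\mid d$. The second component of \eqref{eq:Psi} makes sense for all divisors prime to $f_1f_1^*$, and it satisfies the hypotheses of Theorem \ref{thm:cft} with that modulus. By uniqueness, the resulting cover is the intermediate cover of $X_c\to\PP^1$ with group $\Z/r\Z$. This cover is therefore unramified at $f$ and $f^*$, with Frobenius elements $b+cm$ and $-b+cm$. Both are non-zero, and they remain so after multiplication by $d/m$. Hence the intermediate cover has no $\F_{q^d}$-point over $\xi$, and neither does $X_c$.

For every other $\xi$, the divisor $(d/\deg v)\,v$ is $P_\xi$. Suppose that $\Psi_c(P_\xi)$ is trivial. The first component of \eqref{eq:PsiP} gives $P_\xi(\alpha)=P_\xi^*(\alpha)$. The second gives
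\[
\chi\left(\frac{P_\xi(\beta)}{P_\xi^*(\beta)}\right)\ =\ -cd\ \ne\ 0.
\]
This shows that $P_\xi\ne P_\xi^*$, and also that $c$ is determined by $\xi$. Thus only the elements counted by $T_d$ contribute, and each contributes $|G|\le rq^m$ points for at most one $c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pointless}}

\begin{proof}[Proof of Theorem \ref{thm:pointless}]
By Lemma \ref{lem:gap} we have $T_d=0$ for $d\le2m$. Proposition \ref{prop:points} then gives
\begin{equation}\label{eq:nopoints}
N_d(X_c)\ =\ 0\qquad\text{for all $d\le2m$ and all admissible $c$.}
\end{equation}
Taking $m=\lceil n/2\rceil\le n$ and applying Lemma \ref{lem:genus} proves the theorem, except when $q=2$ and $n\in\{3,4\}$. In those two cases take $m=3$ and $r=11$. The genus is then at most $11\cdot12\cdot8=1056$, which is less than $43\cdot3^2\cdot2^2$.
\end{proof}

\section{Extremal Values}\label{sec:extremal}

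We keep the notation of Section \ref{sec:curves}. To prove Theorem \ref{thm:main} we must show that $X_c$ does not have too many points in the degrees just above $2m$. Counting all polynomials with $P(\alpha)=P^*(\alpha)$ gives only $T_d\ll dq^{d-m}$, and the resulting error is as large as the main term in \eqref{eq:maingamma}. We remove the factor $d$ by using the fact that $P_\xi$ is almost always irreducible.

\subsection{A sieve bound}

For a polynomial $Q$ in $x$ or in $t$, write $|Q|=q^{\deg Q}$, with the degree taken in that variable. If $\pi\ne\pi^*$ is a monic irreducible in $\F_q[x]$, then by \eqref{eq:parity} we have $\pi\pi^*=\varpi(t)$ for a monic $\varpi\in\F_q[t]$ of the same degree as $\pi$. This $\varpi$ is irreducible, since neither $\pi$ nor $\pi^*$ lies in $\F_q[t]$. We call such $\varpi$ \emph{split}. Comparing cardinalities, we see that the natural maps from $\F_q[t]/(\varpi)$ to $\F_q[x]/(\pi)$ and to $\F_q[x]/(\pi^*)$ are isomorphisms. In particular $ff^*=F(t)$ with $F$ split of degree $m$.

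For $y\ge1$, Lemma \ref{lem:count} and the bound $q^j/j$ for the number of monic irreducibles of degree $j$ give
\begin{equation}\label{eq:mertens}
\sum_{\substack{\varpi\ {\rm split}\\ 2\le\deg\varpi\le y}}\frac2{|\varpi|}\ =\ \log y+O(1),\qquad
\sum_{\substack{\varpi\ {\rm split}\\ \deg\varpi\le y}}\frac{2\deg\varpi}{|\varpi|}\ \le\ y.
\end{equation}

\begin{lem}\label{lem:sieve}
Let $d\ge3$, let $B\in\F_q[t]$ be non-zero, and put $R=\epsilon_{d+1}F(t)B(t)$. The number of monic irreducible $P\in\F_q[x]$ of degree $d$ with $P-P^*=R$ is
\begin{equation}
\ll\ \frac{q^{d/2}}{d}\prod_{\varpi\mid B}\left(1+\frac4{|\varpi|}\right),
\end{equation}
where the product is over the monic irreducible factors of $B$ in $\F_q[t]$.
\end{lem}

\begin{proof}
The bound is trivial for bounded $d$, so let $d\ge9$. We may assume that some monic $P_0$ of degree $d$ satisfies $P_0-P_0^*=R$. By \eqref{eq:parity}, all such polynomials are given by
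\[
P_A\ =\ P_0+\epsilon_dA(t),\qquad A\in\F_q[t],\quad\deg A<k,
\]
where $k=\lceil(d-\deg\epsilon_d)/2\rceil$. Note that $|k-d/2|\le1/2$.

Let $\mathcal P$ be the set of split $\varpi$ with $2\le\deg\varpi\le k/4$ and $\varpi\nmid FB$. Take $\varpi=\pi\pi^*$ in $\mathcal P$. The polynomial $2x-1$ is prime to $\pi$ and $\pi^*$, so each of the conditions $\pi\mid P_A$ and $\pi^*\mid P_A$ singles out one residue class of $A$ modulo $\varpi$. The two classes are distinct. Otherwise $\pi\pi^*$ would divide some $P_A$, hence also $P_A^*$ and $R$, contrary to $\varpi\nmid FB$. If $P_A$ is irreducible, then $A$ avoids both classes.

We now run Selberg's sieve, which here has no error term. Put $w(\varpi)=2/(|\varpi|-2)$. Define $\psi_\varpi(A)=-1$ if $A$ lies in one of the two classes, and $\psi_\varpi(A)=w(\varpi)$ otherwise. As $A$ runs over the residues modulo $\varpi$, this function has mean $0$ and mean square $w(\varpi)$. Extend $w$ and $\psi$ multiplicatively to products $Q$ of distinct elements of $\mathcal P$, and set
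\[
\Phi(A)\ =\ \sum_{\deg Q\le k/2}\psi_Q(A),\qquad W\ =\ \sum_{\deg Q\le k/2}w(Q).
\]
The polynomials of degree less than $k$ are exactly equidistributed to every modulus of degree at most $k$. Hence the $\psi_Q$ in this sum are pairwise orthogonal, and $\sum_A\Phi(A)^2=q^kW$. If $P_A$ is irreducible then $\Phi(A)=W$. So at most $q^k/W$ of the $P_A$ are irreducible.

To bound $W$ from below, form a random $Q$ by including each $\varpi\in\mathcal P$ independently with probability $2/|\varpi|$. A given $Q$ occurs with probability $w(Q)\prod_{\varpi\in\mathcal P}(1-2/|\varpi|)$. By \eqref{eq:mertens} the expected degree of $Q$ is at most $k/4$, so $\deg Q\le k/2$ with probability at least $1/2$. Therefore
\[
\frac1W\ \le\ 2\prod_{\varpi\in\mathcal P}\left(1-\frac2{|\varpi|}\right)\ \ll\ \frac1k\prod_{\varpi\mid FB}\left(1+\frac4{|\varpi|}\right).
\]
In the last step we used \eqref{eq:mertens} and the inequality $(1-2/z)^{-1}\le1+4/z$ for $z\ge4$. As $F$ is irreducible, it contributes a bounded factor, and the lemma follows.
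\end{proof}

\subsection{Evaluation of $T_d$}

\begin{prop}\label{prop:Td}
For $d>2m$ we have $T_d\ll q^{d-m}$.
\end{prop}

\begin{proof}
The proper subfields of $\F_{q^d}$ contain at most $2q^{d/2}\le2q^{d-m}$ elements. For every other $\xi$ the polynomial $P_\xi$ is irreducible, and each irreducible arises from $d$ values of $\xi$. Suppose that $\xi$ is counted by $T_d$. By Lemma \ref{lem:gap}, \eqref{eq:Rparity} and \eqref{eq:parity},
\[
P_\xi-P_\xi^*\ =\ \epsilon_{d+1}F(t)B(t)\qquad\text{with }B\ne0\text{ and }\deg B\le j:=\lfloor d/2\rfloor-m.
\]
A monic $Q\in\F_q[t]$ has at most $q^{j+1}/|Q|$ non-zero multiples of degree at most $j$. Expanding the product, we find
\[
\sum_{\substack{B\ne0\\ \deg B\le j}}\ \prod_{\varpi\mid B}\left(1+\frac4{|\varpi|}\right)\ \le\ q^{j+1}\prod_\varpi\left(1+\frac4{|\varpi|^2}\right)\ \ll\ q^{d/2-m}.
\]
Lemma \ref{lem:sieve} now gives
\[
T_d\ \ll\ q^{d-m}+d\cdot\frac{q^{d/2}}d\cdot q^{d/2-m}\ \ll\ q^{d-m}. \qedhere
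\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $S_1$ and $S_2$ are non-negative, Theorem \ref{thm:expansion} gives the upper bound in \eqref{eq:maingamma} and the lower bound in \eqref{eq:mainh}. It remains to produce, for each large $g$, a curve $Y$ of genus $g$ for which $S_1(Y)$ and $S_2(Y)$ are small.

Let $m$ be the largest integer with $172m^2q^m\le g$, and recall that $\nu=\lceil2\log_qg\rceil$. Then $m=\log_qg+O(\log\log g)$. Thus for large $g$ we have $m\ge3$ and
\begin{equation}
2m\ <\ \nu\ \le\ 3m,\qquad\nu-2m\ \ll\ \log\log g.
\end{equation}
By \eqref{eq:nopoints} and Propositions \ref{prop:points} and \ref{prop:Td},
\begin{equation}
\sum_{c\ {\rm admissible}}\ \sum_{d\le\nu}\frac{N_d(X_c)}{q^d}\ \le\ r\sum_{2m<d\le\nu}q^{m-d}\,T_d\ \ll\ r\log\log g.
\end{equation}
There are at least $r-3\ge2r/5$ admissible $c$, so for one of them the inner sum is $O(\log\log g)$. Fix such a $c$.

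By Lemma \ref{lem:genus} the genus of $X_c$ is at most $g/4$. Proposition \ref{prop:double} therefore gives a double cover $Y\to X_c$ of genus exactly $g$. We have $N_d(Y)\le2N_d(X_c)$ for all $d$. In particular $N_d(Y)=0$ for $d\le2m$, and
\begin{equation}
S_1(Y)\ \ll\ \log\log g,\qquad S_2(Y)\ \le\ \frac{S_1(Y)}{2m}\ \ll\ \frac{\log\log g}{\log g}.
\end{equation}
Inserting these bounds in Theorem \ref{thm:expansion} proves \eqref{eq:maingamma} and \eqref{eq:mainh}.

Finally, $Y$ has no closed point of degree at most $2m$, while \eqref{eq:weil} shows that $N_d(Y)>0$ as soon as $q^{d/2}\ge2g$. The least degree of a closed point on $Y$ is thus $2\log_qg+O(\log\log g)$.
\end{proof}

\appendix

\section{Double covers of prescribed genus}\label{sec:appendix}

The use of double covers to reach every large genus is due to Elkies, Howe, Kresch, Poonen, Wetherell and Zieve \cite{EHKPWZ}. We include a proof of the statement that we need.

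\begin{prop}\label{prop:double}
Let $X$ be a curve of genus $g_0$ over $\F_q$, and let $g\ge\max(4g_0,28)$. Then there is a curve $Y$ of genus $g$ over $\F_q$ with a morphism $Y\to X$ of degree 2.
\end{prop}

\begin{proof}
Put $a=g-2g_0+1$, so that $a>2g_0$ and $a>14$. By the Riemann-Hurwitz formula, it is enough to find a separable quadratic extension of $\F_q(X)$ whose different has degree $2a$. Such an extension is ramified, so its constant field is $\F_q$.

By \eqref{eq:weil}, the number of points of $X(\F_{q^a})$ defined over no smaller field is at least
\[
N_a-\sum_{j\le a/2}N_j\ \ge\ q^a-(6g_0+4)q^{a/2}\ \ge\ q^a-(3a+4)q^{a/2}\ \ge\ \frac{q^a}2.
\]
Hence $X$ has at least $q^a/2a$ closed points of degree $a$.

Suppose that $q$ is even, and let $v$ be one of these points. Since $a>g_0$, the Riemann-Roch theorem gives a function $\phi$ with a simple pole at $v$ and no other pole. The extension $y^2+y=\phi$ is ramified only at $v$, with different exponent 2, as required.

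Suppose that $q$ is odd. The group $\Pic^0(X)/2\Pic^0(X)$ has order at most $4^{g_0}$, and $4^{g_0}<2^a<q^a/2a$. So there are distinct closed points $v_1,v_2$ of degree $a$ whose difference is divisible by 2 in $\Pic^0(X)$. Write $v_1-v_2+2E=\dv\phi$. The extension $y^2=\phi$ is ramified exactly at $v_1$ and $v_2$, and its different has degree $2a$.
\end{proof}

\end{document}
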